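# Perfectoidness is not a local property of stably uniform rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we construct a stably uniform, hence sheafy, Banach $\mathbf C_p$-algebra that is not perfectoid, although its adic spectrum is covered by two affinoid perfectoid rational subsets. This answers a question of Scholze in the negative. The algebra is the completed limit of a tower of affinoid curves built by pinching. We also find the sharp threshold: a uniform algebra with a two-term perfectoid Laurent cover is perfectoid if the integral Čech $H^1$ is killed by an element of valuation less than $p/(p-1)$, and this constant cannot be increased.

## 1. Introduction

### The problem and previous results

Scholze conjectured that a complete Tate algebra $A$ over a perfectoid field is perfectoid whenever $\operatorname{Spa}(A,A^+)$ is covered by rational subsets with perfectoid rings of functions [Sch13, Conjecture 2.16]. The following was known.

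* Buzzard and Verberkmoes gave a counterexample that is neither uniform nor sheafy [BV, §4.2]. They record Scholze's question whether the conjecture holds for uniform $A$, and they ask the same for stably uniform $A$.
* In characteristic $p$ the statement is true for stably uniform $A$, and more generally for sheafy $A$. See [BV, Corollary 10], [Mih, Corollary 4.12] and [KL, Proposition 3.1.16].
* In any characteristic, Mihara proved it for sheafy $A$ under an almost-acyclicity hypothesis [Mih, Theorem 4.11].

To my knowledge, the uniform, stably uniform and sheafy cases have all remained open in characteristic $0$. This is why an "affinoid perfectoid space" has to be distinguished from a perfectoid space that is affinoid [SW, Remark 7.1.3].

### Results

Let $C$ be a complete algebraically closed extension of $\mathbf Q_p$, and put
$$\omega=|p|^{p/(p-1)}.$$
Uniform Banach algebras always carry their spectral norms. For a uniform Banach $C$-algebra $A$ and $f\in A$ there is an exact sequence
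$$0\to A\to A\langle f\rangle\oplus A\langle 1/f\rangle\to A\langle f^{\pm1}\rangle\to0. \tag{1}$$
Suppose that $A\langle f\rangle$ and $A\langle 1/f\rangle$ are perfectoid. Let $\gamma(A,f)$ be the infimum of all $M>0$ such that every $g\in A\langle f^{\pm1}\rangle$ can be written as $b_1-b_2$ with $b_1\in A\langle f\rangle$, $b_2\in A\langle 1/f\rangle$ and $\|b_i\|\le M\|g\|$.

**Theorem A.** *There is a tower $\operatorname{Sp}C\langle z\rangle=X_0\leftarrow X_1\leftarrow\cdots$ of reduced affinoid curves, with finite surjective transition maps, with the following properties. Let $A$ be the completion of $\bigcup_n\mathcal O(X_n)$ for the supremum norm, and let $f=z/p$. Then:*

1. *$A$ is stably uniform, hence sheafy;*
2. *$A\langle f\rangle$ and $A\langle 1/f\rangle$ are perfectoid;*
3. *$A$ is not perfectoid;*
4. *$\gamma(A,f)=1/\omega$.*

Every perfectoid field of characteristic $0$ embeds in some $C$, so this is a counterexample over each such field. The constant in part 4 is the smallest possible.

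**Theorem B.** *Let $A$ be a uniform Banach $C$-algebra and $f\in A$. Suppose that $A\langle f\rangle$ and $A\langle 1/f\rangle$ are perfectoid. If $\gamma(A,f)<1/\omega$, then $A$ is perfectoid.*

**Corollary C.** *Let $A$ be as in Theorem A and let $X=\operatorname{Spa}(A,A^\circ)$.*

1. *$X$ is an affinoid adic space and a perfectoid space, and $H^i(X,\mathcal O)=0$ for $i>0$. But $X$ is not affinoid perfectoid.*
2. *The tilt $X^\flat$ is not affinoid, and $H^1(X^\flat,\mathcal O)\neq0$.*

Thus Serre's cohomological criterion fails for affinoid perfectoid spaces, and tilting preserves neither affinoidness nor acyclicity of the structure sheaf.

### Method

The starting point is Temkin's analysis of pinchings [Tem]. A pinching $\mathcal A\times_{\mathcal B}\mathcal B'$ of affinoid algebras is locally affinoid, but by an example of Liu [Liu] it need not be affinoid. Temkin identifies the cause. The surjection $\mathcal A\to\mathcal B$ need not be surjective on power-bounded elements, and this defect disappears after localization.

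We use the same defect to obstruct perfectoidness. Our ring has two points $x\ne y$ with
$$|F(x)-F(y)|\le|p|^{1/2}\qquad\text{for all }F\in A^\circ .$$
So $A\to C\times C$ is surjective, but far from surjective on power-bounded elements. This cannot happen in a perfectoid ring.

Pinching is also how we preserve the defect. Each time we adjoin a $p$-th root needed on one chart, we pinch the resulting cover at many points outside that chart. A second kind of pinching keeps $\gamma$ bounded, which gives stable uniformity.

Two ideas come from complex analysis. One is Myrberg's observation that bounded functions on a heavily branched cover of the disc come from the disc [Myr]. The other is Cole's construction of uniform algebras by repeatedly adjoining roots [Col]. In that language, $x$ and $y$ lie in one Gleason part.

Our curves are singular and reducible. We make no claim about towers with finite étale transition maps.

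## 2. Conventions and quoted results

Let $\mathfrak m\subset\mathcal O_C$ be the maximal ideal. A Banach $C$-algebra $S$ is *uniform* if $S^\circ$ is bounded. Then the spectral norm defines the topology and has unit ball $S^\circ$. Continuous homomorphisms do not increase spectral norms. The algebra $S$ is *stably uniform* if all its rational localizations are uniform. It is *perfectoid* if it is uniform and Frobenius is surjective on $S^\circ/p$.

We use the following results.

**(F1)** [Sch12, Theorem 6.3] If $S$ is perfectoid, then $\operatorname{Spa}(S,S^+)$ is sheafy. Its rational localizations are perfectoid and commute with tilting. For $i>0$, $H^i(\mathcal O)=0$ and $H^i(\mathcal O^+)$ is killed by $\mathfrak m$.

Since Čech $H^1$ injects into $H^1$, it follows that $\gamma(S,f)\le1$ for every $f\in S$.

**(F2)** [Sch12, §5] The tilt $S^\flat$ is a perfect uniform Banach $C^\flat$-algebra, functorial in $S$. The map $\sharp:S^\flat\to S$ is multiplicative and norm-preserving. It induces a ring isomorphism $S^{\flat\circ}/p^\flat\cong S^\circ/p$, where $(p^\flat)^\sharp=p$. Moreover
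$$(g+h)^\sharp=\lim_n\big((g^{1/p^n})^\sharp+(h^{1/p^n})^\sharp\big)^{p^n}.$$

**(F3)** [SW, Theorem 17.1.3] $\mathcal O$ and $\mathcal O^+$ are sheaves for the v-topology on perfectoid spaces. On an affinoid perfectoid space over $C$, $H^1_v(\mathcal O^+)$ is killed by $\mathfrak m$. A surjective map of affinoid perfectoid spaces is a v-cover.

**(F4)** [BV, Corollary 4 and Theorem 7] The sequence (1) is exact for uniform $A$. Stably uniform rings are sheafy (see also [Mih]).

**(F5)** [BGR, 6.2.4/1 and 6.4.3/1] A reduced affinoid $C$-algebra $R$ is uniform, and $R^\circ$ is a quotient of some $\mathcal O_C\langle t_1,\dots,t_n\rangle$.

In particular $R^\circ$ has a countable subset whose $\mathcal O_C$-span is dense. We call such a subset a *spanning set*.

Points of rigid spaces are $C$-points. We write $B(a,\delta)$ for the closed disc with centre $a$ and radius $\delta$. All radii lie in $|C^\times|$.

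## 3. Curves over the disc

Put $T=C\langle z\rangle$, $D=\operatorname{Sp}T$, $r=|p|$ and $f=z/p$.

A *curve* will mean $X=\operatorname{Sp}R$, where $R$ is a nonzero reduced $T$-algebra that is finite and free as a $T$-module. Morphisms of curves are over $D$. A *cover* is a faithfully flat morphism of curves.

The ring $T$ is a principal ideal domain of characteristic $0$. Hence a finite free $T$-algebra is reduced exactly when it is generically étale. This gives three ways of producing curves.

* Every $T$-subalgebra of $\mathcal O(X)$ defines a curve.
* If $Y'\to Y$ is a cover and $\Sigma\to Y$ is a morphism of curves, then $Y'\times_Y\Sigma$ is a curve and a cover of $\Sigma$.
* If $g\in\mathcal O(X)$ is not a zero divisor, then $\mathcal O(X)[u]/(u^p-g)$ defines a cover of $X$.

Set
$$W_0=D,\qquad W_1=\{|z|\le r\},\qquad W_2=\{r\le|z|\le1\},\qquad W_{12}=\{|z|=r\}.$$
For $i\in\{0,1,2,12\}$ let $\mathcal O_i(X)=\mathcal O(X)\otimes_T\mathcal O(W_i)$. This is a reduced affinoid algebra, with supremum norm $\|\cdot\|_i$. Since $\mathcal O(X)$ is free over $T$, the sequence
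$$0\to\mathcal O(X)\to\mathcal O_1(X)\oplus\mathcal O_2(X)\to\mathcal O_{12}(X)\to0 \tag{2}$$
is exact.

For $G\in\mathcal O(X)$ and $V\subset D$, let $|G|_V$ be the supremum of $|G|$ over the points above $V$. For $V=B(0,t)$ we write $|G|_t$.

**Lemma 3.1.** *Let $Z$ be a curve and $G\in\mathcal O(Z)^\circ$.*

*(a) If $0<t\le t'<1$, then $|G|_{t'}\le|G|_t^{\,\log t'/\log t}$.*

*(b) Let $\rho<1$ and $\delta=\rho^{1+\kappa}$ with $\kappa>0$. Let $a_1,\dots,a_m$ have absolute value $\rho$ and mutual distances $\rho$, and put $V=\bigcup_jB(a_j,\delta)$. Then $|G|_\rho\le|G|_V^{\,m/(m+\kappa)}$.*

*Proof.* Let $u^n+c_1u^{n-1}+\dots+c_n$ be the characteristic polynomial of $G$ over $T$. Its roots at $a\in D$ are the values of $G$ above $a$. Therefore $|G|_V=\max_l|c_l|_V^{1/l}$ for every $V\subset D$, and $c_l\in T^\circ$. So we may assume $Z=D$ and $G\ne0$.

(a) Write $G=\sum b_nz^n$ and $\tau=\log t'/\log t\in(0,1]$. Since $|b_n|\le 1$, we have $|b_n|t'^n\le(|b_n|t^n)^\tau$.

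(b) By Weierstrass preparation, $G=v\prod_l(z-b_l)$ with $|b_l|\le1$, where $|v|$ is constant and at most $1$. Let $N$ be the number of $l$ with $|b_l|\le\rho$. Then $|G|_\rho\le\rho^N$.

For some $j$, at most $N/m$ of the $b_l$ satisfy $|b_l-a_j|<\rho$. All the others satisfy $|b_l-a_j|=\max(\rho,|b_l|)$. Hence
$$|G|_V\ge|G|_{B(a_j,\delta)}\ge|G|_\rho(\delta/\rho)^{N/m}=|G|_\rho(\rho^N)^{\kappa/m}\ge|G|_\rho^{1+\kappa/m}.\qquad\square$$

**Lemma 3.2.** *Let $Z$ be a curve and $\rho<1$. There are $\delta<\rho$ and infinitely many $a\in C$, of absolute value $\rho$ and at mutual distances $\rho$, with the following property. Every point of $Z$ above $B(a,\delta)$ lies on a section $B(a,\delta)\to Z$.*

*Proof.* Choose $u\in\mathcal O(Z)^\circ$ generating the étale algebra $\mathcal O(Z)\otimes_T\operatorname{Frac}T$. Let $\chi(z,U)\in T^\circ[U]$ be its characteristic polynomial, with discriminant $d\neq0$. Then $\mathcal O(Z)[1/d]=T[1/d][U]/(\chi)$.

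Put $\mu=|d|_\rho\le 1$ and choose $\delta<\min(\rho,\mu^2)$. On the circle $|a|=\rho$ we have $|d(a)|=\mu$ outside finitely many open discs of radius $\rho$. Fix such an $a$. Elements of $T^\circ$ vary by at most $\delta$ on $B(a,\delta)$, so $d$ is invertible there.

Each root $u_0$ of $\chi(a,U)$ lies in $\mathcal O_C$ and satisfies $|\partial_U\chi(a,u_0)|\ge\mu$. On $B(a,\delta)$ we therefore have $|\chi(z,u_0)|\le\delta<\mu^2$ and $|\partial_U\chi(z,u_0)|\ge\mu$. Newton's iteration lifts $u_0$ to a root of $\chi$ in $\mathcal O(B(a,\delta))$. So $\chi$ splits completely over this ring. $\square$

**Lemma 3.3.** *Let $X$ be a curve, $i\in\{0,1,2\}$ and $g\in\mathcal O_i(X)^\circ$. There are a cover $\Sigma\to X$ and $u\in\mathcal O_i(\Sigma)^\circ$ with $\|u^p-g\|_i\le|p|$.*

*Proof.* By density there are $g'\in\mathcal O(X)$ and $k\ge0$ with $\|g-g'/z^{pk}\|_i\le|p|$, where $k=0$ unless $i=2$. After adding a small constant, $g'$ is not a zero divisor. Adjoin a $p$-th root of $g'$ and divide it by $z^k$. $\square$

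**Towers.** Let $X_0\leftarrow X_1\leftarrow\cdots$ be surjective morphisms of curves. Pullback is isometric for each norm $\|\cdot\|_i$. The completion of $\bigcup_n\mathcal O_i(X_n)$ is uniform, and $\bigcup_n\mathcal O_i(X_n)^\circ$ is dense in its unit ball. Every point of $X_n$ above $W_i$ lifts to a continuous $C$-valued point of this completion.

The $p$-th powers modulo $p$ form an $\mathcal O_C$-module. So the completion is perfectoid provided that, for each $n$, every member of a spanning set of $\mathcal O_i(X_n)^\circ$ becomes a $p$-th power modulo $p$ at some later level.

We will build towers in which each $X_n$ comes with a sequence of tasks, and a task stays solved under pullback. Fix a bijection $m\mapsto(n(m),l(m))$ from $\mathbf N$ to $\mathbf N^2$ with $n(m)\le m$. In passing from $X_m$ to $X_{m+1}$, we solve the pullback of the $l(m)$-th task of $X_{n(m)}$. Then every task is eventually solved.

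Apply this procedure to Lemma 3.3 with $i=0$, inserting steps that adjoin successive $p$-th roots of $z$. We obtain:

**Lemma 3.4.** *Every curve $X$ admits a tower of covers $X=\Sigma_0\leftarrow\Sigma_1\leftarrow\cdots$ such that $\bigcup_n\mathcal O(\Sigma_n)$ contains compatible roots $z^{1/p^k}$ and has perfectoid completion $S$.* $\square$

**Lemma 3.5.** *Let $X$ be a curve and $M>1$. Let $\alpha_i\in\mathcal O_i(X)$, for $i=1,2$, satisfy $\|\alpha_1-\alpha_2\|_{12}\le1$. There are a cover $\Sigma\to X$ and $w\in\mathcal O(\Sigma)$ with $\|\alpha_i-w\|_i\le M$ for $i=1,2$.*

*Proof.* Take $S$ from Lemma 3.4, and put $S_1=S\langle f\rangle$ and $S_2=S\langle1/f\rangle$. By (F1), $\alpha_1-\alpha_2=b_1-b_2$ with $b_i\in S_i$ and $\|b_i\|\le M$. The elements $\alpha_i-b_i$ glue to some $w'\in S$.

Choose $n$ and $w\in\mathcal O(\Sigma_n)$ with $\|w-w'\|\le1$. A point of $\Sigma_n$ above $W_i$ lifts to a point of $S$, which extends to $S_i$. Evaluating there gives $|\alpha_i-w|\le M$. $\square$

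## 4. A Schwarz lemma and a descent statement

The first lemma concerns multivalued functions whose branches are close to each other. It is essential that the conclusion loses no precision and that the radius $\omega$ does not depend on the number of branches. The proof uses the standard Galois computation on the perfectoid disc, which goes back to Tate and Faltings.

**Lemma 4.1.** *Let $X$ be a curve, $F\in\mathcal O(X)^\circ$ and $\omega\le\theta<1$. Suppose that $|F(P)-F(Q)|\le\theta$ whenever $z(P)=z(Q)$. Then the same inequality holds whenever $z(P)=0$ and $|z(Q)|\le\omega$.*

*Proof.* Take $\Sigma_n$ and $S$ from Lemma 3.4. Put $\widetilde T=C\langle z^{1/p^\infty}\rangle$, $\widetilde D=\operatorname{Spa}(\widetilde T,\widetilde T^\circ)$ and $V=\operatorname{Spa}(S,S^\circ)$.

We first check that $V\to\widetilde D$ is surjective. The homomorphism $\bigcup_kC\langle z^{1/p^k}\rangle\to\bigcup_n\mathcal O(\Sigma_n)$ is injective and integral. So a valuation coming from $\widetilde D$ extends to $\bigcup_n\mathcal O(\Sigma_n)$, with value group torsion over the original one. The extension is at most $1$ on each $\mathcal O(\Sigma_n)^\circ$, because this ring is integral over $T^\circ$. Hence it is continuous and defines a point of $V$. In the same way, $C$-points lift to $C$-points.

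Choose $\varpi,c\in C$ with $\theta<|\varpi|<|c|<1$. Then $\theta'=|\varpi/c|$ lies in $(\theta,1)$ and can be made arbitrarily close to $\theta$.

The function $(\mathrm{pr}_1^*F-\mathrm{pr}_2^*F)/\varpi$ is topologically nilpotent on $X\times_DX$. Its pullback to $V\times_{\widetilde D}V$ is therefore a Čech $1$-cocycle with values in $\mathcal O^+$. By (F3), $c$ times this cocycle equals $\mathrm{pr}_1^*H-\mathrm{pr}_2^*H$ for some $H\in S^\circ$. By (F3) again, $F-(\varpi/c)H$ descends to an element
$$G=\sum_{\alpha\in\mathbf Z[1/p]_{\ge0}}c_\alpha z^\alpha\in\widetilde T .$$
We have $\|F-G\|\le\theta'$ in $S$. Evaluating at $C$-points gives $\|G\|\le 1$, so all $|c_\alpha|\le1$.

Let $\phi$ be the automorphism $z^{1/p^k}\mapsto\zeta_{p^k}z^{1/p^k}$ of $\widetilde T$, for a compatible system of primitive roots of unity. A $C$-point of $\widetilde D$ and its translate by $\phi$ lie above the same point of $D$. The hypothesis on $F$ thus gives $\|\phi G-G\|\le\theta'$.

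Let $\alpha=j/p^k$ with $p\nmid j$ and $k\ge1$. Then $|\zeta_{p^k}^j-1|=\omega^{1/p^k}\ge\omega^\alpha$, so $|c_\alpha|\omega^\alpha\le\theta'$. For integers $\alpha\ge1$ we also have $|c_\alpha|\omega^\alpha\le\omega\le\theta'$.

Hence $|G-c_0|\le\theta'$ where $|z|\le\omega$, and so $|F-c_0|\le\theta'$ there. This gives $|F(P)-F(Q)|\le\theta'$. Now let $\theta'\to\theta$. $\square$

For a cover $Y'\to Y$ and $F\in\mathcal O(Y')^\circ$, define
$$\operatorname{osc}_Y(F;t)=|\mathrm{pr}_1^*F-\mathrm{pr}_2^*F|_t ,$$
computed on the curve $Y'\times_YY'$. This is the largest variation of $F$ on a fibre of $Y'\to Y$ above $|z|\le t$.

Call two points $P,Q$ of a curve $Y$ *$\rho$-linked* if there is a morphism of rigid spaces $\iota:D\to Y$, not necessarily over $D$, such that
$$|z\circ\iota|\le\rho,\qquad \iota(0)=P,\qquad \iota(s)=Q\ \text{ for some }|s|\le\omega.$$
Constant maps are allowed.

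**Corollary 4.2.** *Suppose that $\operatorname{osc}_Y(F;\rho)\le\theta$ with $\omega\le\theta<1$. If $P',Q'\in Y'$ lie above $\rho$-linked points of $Y$, then $|F(P')-F(Q')|\le\theta$.*

*Proof.* The space $Y'\times_{Y,\iota}D$ is finite and faithfully flat over the second factor. Its underlying reduced space is therefore a curve. Apply Lemma 4.1 to this curve. $\square$

**Definition.** Let $x,y$ be points of a curve $X$ and let $\frac12\le e\le1$. The triple $(X,x,y)$ is *$e$-tight* if, for every cover $X'\to X$ and every $F\in\mathcal O(X')^\circ$ with $\operatorname{osc}_X(F;r)\le r^e$, we have
$$|F(x')-F(y')|\le r^{1/2}\qquad\text{for all $x'$ above $x$ and $y'$ above $y$.}$$

Taking $X'=X$ shows that an $e$-tight triple satisfies
$$|F(x)-F(y)|\le r^{1/2}\qquad\text{for all }F\in\mathcal O(X)^\circ. \tag{3}$$
If $|y_0|=r\omega$, then $(D,0,y_0)$ is $\frac12$-tight, by Corollary 4.2 with $\iota(s)=ps$.

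Passing to a cover can destroy tightness. The next proposition recovers it, with an arbitrarily small increase of $e$, once the sheets are linked above finitely many points. These points can be chosen outside either chart.

**Proposition 4.3.** *Let $\pi:\Sigma\to X$ be a cover, $Z=\Sigma\times_X\Sigma$, $i\in\{1,2\}$ and $\frac12\le e<e^+\le1$. There are radii $\delta<\rho<1$ and a finite set $E\subset\{|z|=\rho\}$, disjoint from $W_i$, with the following properties.*

*(a) For $a\in E$, every point of $Z$ above $B(a,\delta)$ lies on a section $B(a,\delta)\to Z$.*

*(b) Let $j:\Sigma\to Y$ be a morphism of curves such that $j(P)$ and $j(Q)$ are $\rho$-linked for every $(P,Q)\in Z$ above $E$. Let $\tilde x,\tilde y\in\Sigma$. If $(X,\pi\tilde x,\pi\tilde y)$ is $e$-tight, then $(Y,j\tilde x,j\tilde y)$ is $e^+$-tight.*

*Proof.* Put $\rho=r^\tau$ for a positive rational $\tau$, with $\tau<1$ if $i=1$ and $\tau>1$ if $i=2$. Then the circle $|z|=\rho$ misses $W_i$. Take $\tau$ so close to $1$ that $\eta=\min(\tau,1/\tau)$ satisfies $\eta e^+>e$.

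Lemma 3.2 for $Z$ gives $\delta$ and infinitely many centres. Define $\kappa>0$ by $\delta\omega=\rho^{1+\kappa}$. Choose $m$ with
$$\eta e^+\frac m{m+\kappa}\ge e,$$
and let $E$ consist of $m$ of the centres. Then (a) holds.

For (b), let $Y'\to Y$ be a cover and let $F\in\mathcal O(Y')^\circ$ satisfy $\operatorname{osc}_Y(F;r)\le r^{e^+}$. Put $\theta=r^{\min(1,\tau)e^+}$, so that $\omega<\theta<1$. Then
$$\operatorname{osc}_Y(F;\rho)\le\theta.$$
This is trivial if $\rho<r$, and follows from Lemma 3.1(a) if $\rho>r$.

The curve $\Sigma'=Y'\times_Y\Sigma$ is a cover of $\Sigma$, hence of $X$. Regard $F$ as a function on $\Sigma'$, and put $G=\mathrm{pr}_1^*F-\mathrm{pr}_2^*F$ on the curve $\Sigma'\times_X\Sigma'$. We claim that
$$|G|_{B(a,\delta\omega)}\le\theta\qquad\text{for all }a\in E. \tag{4}$$

A point of $\Sigma'\times_X\Sigma'$ above this disc consists of a point $(P,Q)\in Z$ and lifts $P',Q'\in Y'$ of $j(P),j(Q)$. Take a section $B(a,\delta)\to Z$ through $(P,Q)$, and let $(P_0,Q_0)$ be its value at $a$. The two components of the section show that $j(P_0),j(P)$ are $\rho$-linked and that $j(Q_0),j(Q)$ are $\rho$-linked. By hypothesis $j(P_0),j(Q_0)$ are $\rho$-linked too. Choose lifts of $j(P_0)$ and $j(Q_0)$ to $Y'$ and apply Corollary 4.2 three times. This gives $|F(P')-F(Q')|\le\theta$, proving (4).

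Lemma 3.1(b) now gives $|G|_\rho\le\theta^{m/(m+\kappa)}$. Using Lemma 3.1(a) when $\rho<r$, we obtain
$$\operatorname{osc}_X(F;r)=|G|_r\le|G|_\rho^{\min(1,1/\tau)}\le r^{\eta e^+m/(m+\kappa)}\le r^e .$$

Finally, let $x',y'\in Y'$ lie above $j\tilde x,j\tilde y$. Then $(x',\tilde x)$ and $(y',\tilde y)$ are points of $\Sigma'$ above $\pi\tilde x$ and $\pi\tilde y$. Tightness on $X$ gives $|F(x')-F(y')|\le r^{1/2}$. $\square$

## 5. Two pinchings

Let $X$ be a curve. We consider two kinds of task, to be solved on a curve $Y$ over $X$.

* **Root task.** Given $i\in\{1,2\}$ and $g\in\mathcal O_i(X)^\circ$, find $u\in\mathcal O_i(Y)^\circ$ with $\|u^p-g\|_i\le|p|$.
* **Splitting task.** Given $g\in\mathcal O_{12}(X)^\circ$ and $M>1/\omega$, find $b_i\in\mathcal O_i(Y)$, for $i=1,2$, with $g=b_1-b_2$ and $\|b_i\|_i\le M$.

**Proposition 5.1.** *Let $(X,x,y)$ be $e$-tight and let $e<e^+\le1$. Given a task of either kind, there are a surjective morphism of curves $Y\to X$ and points $x^+,y^+$ above $x,y$ such that the task is solved on $Y$ and $(Y,x^+,y^+)$ is $e^+$-tight.*

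*Proof.* In both cases we construct a cover $\pi:\Sigma\to X$ and a factorization $\Sigma\xrightarrow{j}Y\to X$ satisfying the linking hypothesis of Proposition 4.3(b). We then take $x^+,y^+$ to be the images under $j$ of any lifts of $x,y$ to $\Sigma$. Surjectivity and tightness follow.

**Root task.** Take $\Sigma$ from Lemma 3.3, and take $E$ from Proposition 4.3 for the same $i$. Put $h=\prod_{a\in E}(z-a)$. Define $Y$ by pinching the fibres of $\pi$ above $E$:
$$\mathcal O(Y)=\mathcal O(\Sigma)\times_{\mathcal O(\Sigma)/h}\mathcal O(X)/h=\mathcal O(X)+h\,\mathcal O(\Sigma).$$
For $(P,Q)\in Z$ above $E$ we have $j(P)=j(Q)$, so these points are $\rho$-linked. Since $h$ is invertible on $W_i$, we have $\mathcal O_i(Y)=\mathcal O_i(\Sigma)$. Hence the task is solved on $Y$.

**Splitting task.** Choose $\sigma\in|C^\times|$ with $\sigma<1$ and $1/(\sigma^2\omega)\le M$. By (2), $g=\alpha_1-\alpha_2$ with $\alpha_i\in\mathcal O_i(X)$. Lemma 3.5 gives a cover $\pi:\Sigma\to X$ and $w\in\mathcal O(\Sigma)$ with
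$$\|\alpha_i-w\|_i\le1/\sigma\qquad(i=1,2).$$
Apply Proposition 4.3 with $i=2$ to get $\rho$, $\delta$ and $E\subset W_1$.

We cannot simply identify the sheets above $E$, because $w$ would not descend. Instead we join them by auxiliary curves. Choose $\lambda\in C$ with $|\lambda|=\sigma\omega$, and $k\ge1$ with $\sigma^{k+1}\le\delta$. For each of the finitely many points $\xi=(P,Q)\in Z$ above a point $a\in E$, put
$$\Gamma_\xi=\operatorname{Sp}\ \mathcal O(\Sigma)[s]\big/\big(s^k(s-\lambda)-(z-a)\big).$$
The polynomial is monic in $s$ and separable over $\operatorname{Frac}T$, so $\Gamma_\xi$ is a curve. We have $|s|\le1$ on $\Gamma_\xi$, and $\Gamma_\xi$ contains the points $(P,0)$ and $(P,\lambda)$.

Let $Y$ be the pinching of $\Sigma\sqcup\bigsqcup_\xi\Gamma_\xi$ that glues $(P,0)\in\Gamma_\xi$ to $P\in\Sigma$ and $(P,\lambda)\in\Gamma_\xi$ to $Q\in\Sigma$. That is,
$$\mathcal O(Y)=\Big\{(F,(F_\xi))\in\mathcal O(\Sigma)\times\prod_\xi\mathcal O(\Gamma_\xi)\ :\ F_\xi(P,0)=F(P),\ \ F_\xi(P,\lambda)=F(Q)\ \text{ for all }\xi=(P,Q)\Big\}.$$
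Since $\pi(P)=\pi(Q)$, this ring contains $\mathcal O(X)$. So $Y$ is a curve, and $\pi$ factors through the natural map $j:\Sigma\to Y$.

We check the linking hypothesis for $\xi=(P,Q)$. By Proposition 4.3(a) there is a section $\nu:B(a,\delta)\to\Sigma$ with $\nu(a)=P$. For $|s|\le\sigma$ we have $|s^k(s-\lambda)|\le\delta$. Therefore
$$s\longmapsto\big(\nu(a+s^k(s-\lambda)),\,s\big)$$
maps $B(0,\sigma)$ into the part of $\Gamma_\xi$ where $|z|=\rho$. The composite map to $Y$ sends $0$ to $j(P)$ and $\lambda$ to $j(Q)$. Since $|\lambda|/\sigma=\omega$, these points are $\rho$-linked.

It remains to extend $w$ to $Y$. Put $c_\xi=w(Q)-w(P)$. Since $a\in W_1$ and $\alpha_1(P)=\alpha_1(Q)$, we have $|c_\xi|\le1/\sigma$. The element
$$w^+=\big(w,\ (w+c_\xi s/\lambda)_\xi\big)$$
lies in $\mathcal O(Y)$. Every point of $Y$ comes from $\Sigma$ or from some $\Gamma_\xi$, so
$$\|\alpha_i-w^+\|_i\le\frac1{\sigma|\lambda|}=\frac1{\sigma^2\omega}\le M .$$
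Thus $b_i=\alpha_i-w^+$ solve the task. $\square$

## 6. The counterexample

**Lemma 6.1.** *Let $0\to S\to S_1\oplus S_2\to S_{12}\to0$ be an exact sequence coming from a commutative square of continuous homomorphisms of Banach $C$-algebras.*

*(a) If all four algebras are uniform and $g\in S$, the sequence stays exact after applying $\langle g\rangle$, or $\langle1/g\rangle$, to every term.*

*(b) If $S_1$, $S_2$ and $S_{12}$ are perfectoid, then $S$ is stably uniform.*

*Proof.* (a) Let $q=t-g$ or $q=1-gt$, and let $R$ be one of the four algebras. Since $R$ is uniform, the Gauss norm on $R\langle t\rangle$ is the supremum of the Gauss extensions of the bounded multiplicative seminorms on $R$. Each extension is multiplicative and is at least $1$ on $q$.

So multiplication by $q$ does not decrease norms. It is therefore injective with closed image, and the localization of $R$ is $R\langle t\rangle/(q)$. By the open mapping theorem the given sequence is strict, so it stays exact after applying $\langle t\rangle$. The snake lemma for multiplication by $q$ finishes the proof.

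(b) By the open mapping theorem, $S$ is a closed subalgebra of $S_1\times S_2$, hence uniform. By (a) and (F1), the hypothesis of (b) passes to $S\langle g\rangle$ and $S\langle1/g\rangle$.

Every rational localization is a finite composite of these two operations. Indeed, on a rational subset $\{|g_1|,\dots,|g_n|\le|g|\}$ we have $|g|\ge|p|^N$ for some $N$. So one may first apply $\langle p^N/g\rangle$ and then each $\langle g_l/g\rangle$. $\square$

### Proof of Theorem A

**The tower.** Fix numbers $\frac12=e_0<e_1<\cdots<1$. Start with the $e_0$-tight triple $(X_0,x_0,y_0)=(D,0,y_0)$, where $|y_0|=r\omega$. Attach the following countably many tasks to each $X_n$:

* the root tasks for all members of spanning sets of $\mathcal O_1(X_n)^\circ$ and $\mathcal O_2(X_n)^\circ$;
* the splitting tasks for all members of a spanning set of $\mathcal O_{12}(X_n)^\circ$ and all rational $M>1/\omega$.

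Proposition 5.1 and the procedure of §3 give a tower in which every task is eventually solved. They also give compatible points $x_n,y_n$ such that $(X_n,x_n,y_n)$ is $e_n$-tight.

Let $R_i=\bigcup_n\mathcal O_i(X_n)$, let $A_i$ be its completion, and put $A=A_0$. Since all root tasks are solved, $A_1$ and $A_2$ are perfectoid.

**Exactness.** By (2), the sequence $0\to R_0\to R_1\oplus R_2\to R_{12}\to0$ is exact. Its first map is isometric. We claim that for every $M>1/\omega$, each $g\in R_{12}$ is $b_1-b_2$ with $b_i\in R_i$ and $\|b_i\|\le M\|g\|$.

After scaling, assume that $g\in\mathcal O_{12}(X_n)$ has norm $1$. Write $g=g'+g''$, where $g'$ is a finite $\mathcal O_C$-linear combination of the spanning set and $g''$ is very small. The splitting tasks give the required bound for $g'$. The open mapping theorem for (2) on $X_n$ gives it for $g''$. This proves the claim.

The sequence is therefore strict, so its completion
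$$0\to A\to A_1\oplus A_2\to A_{12}\to0 \tag{5}$$
is exact. Writing $g\in A_{12}$ as a convergent sum of elements of $R_{12}$ of norm at most $\|g\|$, we see that the same bound holds in (5).

**The localizations.** The algebra $A_2\langle f\rangle$ is perfectoid by (F1), hence uniform. The natural maps $R_{12}\to A_2\langle f\rangle\to A_{12}$ do not increase norms, and their composite is isometric. The first map has dense image. Hence $A_2\langle f\rangle=A_{12}$. In the same way $A_1\langle1/f\rangle=A_{12}$.

In particular $A_{12}$ is perfectoid. Lemma 6.1(b) and (F4) now prove part 1.

Apply $\langle f\rangle$ to (5). Since $f$ is power-bounded in $A_1$ and $A_{12}$, Lemma 6.1(a) gives an exact sequence
$$0\to A\langle f\rangle\to A_1\oplus A_{12}\to A_{12}\to0 .$$
Thus $A\langle f\rangle\to A_1$ is bijective, and so is an isomorphism of Banach algebras. Similarly $A\langle1/f\rangle=A_2$. This proves part 2, and shows that $\gamma(A,f)\le1/\omega$.

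**$A$ is not perfectoid.** The sequences $(x_n)$ and $(y_n)$ define continuous $C$-valued points $x,y$ of $A$. Put
$$d=\sup_{F\in A^\circ}|F(x)-F(y)| .$$
Taking $F=z$ gives $d>0$. By (3) and density, $d\le r^{1/2}<1$.

If $A$ were perfectoid, every $F\in A^\circ$ could be written as $G^p+pH$ with $G,H\in A^\circ$. The binomial theorem would then give
$$|F(x)-F(y)|\le\max(d^p,|p|\,d).$$
Hence $d\le\max(d^p,|p|d)<d$, which is absurd. This proves part 3.

Finally, Theorem B, proved independently in §7, gives $\gamma(A,f)\ge1/\omega$. This proves part 4. $\square$

## 7. The sharp threshold

In this section $A$ is any uniform Banach $C$-algebra, and $f\in A$ is such that $A_1=A\langle f\rangle$ and $A_2=A\langle1/f\rangle$ are perfectoid. Then $A_{12}=A\langle f^{\pm1}\rangle$ is perfectoid too. By (F4), $A=A_1\times_{A_{12}}A_2$, and the spectral norm of $A$ is the maximum of those of $A_1$ and $A_2$.

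**Lemma 7.1.** *If $A_1^\flat\oplus A_2^\flat\to A_{12}^\flat$ is surjective, then $A$ is perfectoid.*

*Proof.* By the open mapping theorem there is $M$ such that each $g\in A_{12}^\flat$ is $h_1-h_2$ with $\|h_i\|\le M\|g\|$. Applying this to $g^{p^n}$ and taking $p^n$-th roots, we may take $M$ arbitrarily close to $1$.

Let $F\in A^\circ$. Choose $g_i\in A_i^{\flat\circ}$ with $g_i^\sharp\equiv F\pmod p$. Then $\|g_1-g_2\|\le|p|$ in $A_{12}^\flat$. So $g_1-g_2=h_1-h_2$ with $\|h_i\|\le|p|^{1/2}$. The elements $((g_i-h_i)^{1/p})^\sharp$ glue to some $G\in A^\circ$ with $\|F-G^p\|\le|p|^{1/2}$.

Choose $c\in C$ with $|c|^p=|p|^{1/2}$ and write $F=G^p+c^pF'$ with $F'\in A^\circ$. The same argument gives $G'\in A^\circ$ with $\|F'-G'^p\|\le|p|^{1/2}$. Then $F\equiv(G+cG')^p\pmod p$. $\square$

For $\omega<t<1$ put $\psi(t)=|p|\,t^{1/p}=\omega(t/\omega)^{1/p}$. Then $\omega<\psi(t)<t$, and the iterates $\psi^n(t)$ tend to $\omega$. The next lemma says that $\sharp$ identifies the $1$-units of $S^\flat$ and $S$ up to any precision $t>\omega$.

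**Lemma 7.2.** *Let $S$ be perfectoid and $\omega<t<1$.*

*(a) If $h\in S^\flat$ and $\|h\|\le t$, then $\|(1+h)^\sharp-1-h^\sharp\|\le\psi(t)$.*

*(b) If $\|h\|<1$ and $\|(1+h)^\sharp-1\|\le t$, then $\|h\|\le t$.*

*(c) If $b\in S$ and $\|b\|<1$, there is $h\in S^\flat$ with $\|h\|<1$ and $\|(1+h)^\sharp-1-b\|\le t$.*

*Proof.* (a) By (F2), $(1+h)^\sharp=\lim(1+h_n)^{p^n}$ with $h_n=(h^{1/p^n})^\sharp$. Let $0<j<p^n$ and write $v_p(j)=n-l$, so that $l\ge1$. The term $\binom{p^n}{j}h_n^j$ has norm at most $|p|^lt^{1/p^l}$. For $l=1$ this is $\psi(t)$. For $l\ge2$ it is at most $|p|^2\le\omega<\psi(t)$.

(b) If $\|h\|>t$, apply (a) with $\|h\|$ in place of $t$. It gives $\|(1+h)^\sharp-1\|=\|h\|>t$.

(c) Suppose that $(1+b)/(1+h)^\sharp=1+b'$ with $\|h\|<1$ and $\|b'\|\le t_0$, where $t_0\in|C^\times|\cap(\omega,1)$. This holds initially with $h=0$. By (F2) and scaling, there is $h'$ with $\|h'\|\le t_0$ and $\|b'-h'^\sharp\|\le|p|t_0\le\psi(t_0)$. By (a), replacing $1+h$ with $(1+h)(1+h')$ improves $t_0$ to $\psi(t_0)$. After finitely many steps $t_0\le t$. $\square$

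### Proof of Theorem B

Choose $M$ with $\max(1,\gamma(A,f))<M<1/\omega$. Then choose $t,t'\in|C^\times|$ with
$$\omega<t<1/M,\qquad \max(\psi(t),Mt^2)\le t'<t .$$
Write $\equiv$ for congruence modulo elements of norm at most $t'$.

Let $g\in A_{12}^\flat$ with $\|g\|\le t$. Write $g^\sharp=b_1-b_2$ with $b_i\in A_i$ and $\|b_i\|\le Mt<1$. By Lemma 7.2(c) there are $h_i\in A_i^\flat$ with $\|h_i\|<1$ and $(1+h_i)^\sharp\equiv1+b_i$. By Lemma 7.2(b), $\|h_i\|\le Mt$.

Using Lemma 7.2(a) and $\|g^\sharp b_2\|\le Mt^2$, we find in $A_{12}$ that
$$\big((1+g)(1+h_2)\big)^\sharp\equiv(1+g^\sharp)(1+b_2)\equiv1+b_1\equiv(1+h_1)^\sharp .$$
Lemma 7.2(b), applied to the quotient $(1+g)(1+h_2)/(1+h_1)$, gives $(1+g)(1+h_2)\equiv1+h_1$ in $A_{12}^\flat$. Since $\|gh_2\|\le Mt^2$, we conclude that $g\equiv h_1-h_2$.

So every $g$ of norm at most $t$ is within $t'<t$ of a difference $h_1-h_2$ with $\|h_i\|\le Mt$. Rescaling and iterating shows that $A_1^\flat\oplus A_2^\flat\to A_{12}^\flat$ is surjective. By Lemma 7.1, $A$ is perfectoid. $\square$

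### Proof of Corollary C

By Theorem A, $X$ is an affinoid adic space covered by two affinoid perfectoid spaces with affinoid perfectoid intersection. By (F1), this cover computes the cohomology of $\mathcal O$ on $X$, and its tilt does the same on $X^\flat$.

Exactness of (5) gives $H^i(X,\mathcal O)=0$ for $i>0$. Since $\mathcal O(X)=A$ is not perfectoid, $X$ is not affinoid perfectoid.

The group $H^1(X^\flat,\mathcal O)$ is the cokernel of $A_1^\flat\oplus A_2^\flat\to A_{12}^\flat$, which is nonzero by Lemma 7.1. A perfectoid space over $C^\flat$ that is affinoid is affinoid perfectoid [Mih, Corollary 4.12], and then $H^1(\mathcal O)=0$. Hence $X^\flat$ is not affinoid. $\square$
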